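\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathfrak F}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathrm e}
\newcommand{\gr}{\mathsf g}
\newcommand{\eps}{\varepsilon}

\title{Free spanning forests of surface groups, via the Euclidean disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the free uniform spanning forest of a Cayley graph of a closed hyperbolic surface group is connected. It is a single tree if the graph is planar, and it has infinitely many trees otherwise. This settles, for surface groups, a question of Pete and Tim\'ar on the role of the generating set.

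We also show that the forest is disconnected on the product of a regular hyperbolic tessellation with any finite connected graph having at least one edge. So a stability question of Hutchcroft and Nachmias has a negative answer even for one-ended graphs, and even when the finite graph is a single edge.
\end{abstract}

\maketitle

\section{Introduction}

A uniform spanning tree of a finite graph is connected, but its infinite volume limit need not be. Exhaust an infinite, connected, locally finite graph $G$ by finite connected subgraphs $G_n$. The uniform spanning trees of $G_n$ converge in law to the \emph{free uniform spanning forest} $\F$ of $G$. If the boundary of $G_n$ is first identified to a point, the limit is the \emph{wired} forest. Pemantle \cite{Pem} showed that on $\mathbb Z^d$ the limit is connected exactly when $d\le4$. Benjamini, Lyons, Peres and Schramm \cite{BLPS} characterized connectivity of the wired forest on every graph, in terms of intersections of random walks. Much less is known about the free forest when the two forests differ.

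The best understood case is the planar one. The free forest of a regular tessellation of the hyperbolic plane is connected \cite{BLPS}, and Hutchcroft and Nachmias \cite{HN19} proved the same for every bounded degree graph properly embedded in the plane. Both proofs use planar duality. Hutchcroft and Nachmias asked whether connectivity survives a product with a finite graph, or a rough isometry.

Pete and Tim\'ar \cite{PT} showed that it need not. The free forest is disconnected on the product of a tree of large degree with a suitable large finite graph, and some virtually free groups have Cayley graphs of both kinds. They asked whether every treeable group whose free and wired forests differ has Cayley graphs of both kinds. These examples are quasi-isometric to trees, and the proofs use the tree structure. In that setting a small perturbation is not enough: the free forest of a regular tree times an edge is connected \cite{Tang}.

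The basic one-ended groups covered by their question are the \emph{surface groups}, by which we mean the fundamental groups of closed orientable surfaces of genus at least two. To our knowledge, connectivity of $\F$ has not been decided for their nonplanar Cayley graphs. Our main result decides it for all generating sets. Graphs in this paper are simple, connected and locally finite.

\begin{theorem}\label{T:main}
Let $G$ be a vertex-transitive graph on which a surface group acts freely with finitely many orbits; for instance, a Cayley graph of a group with a surface subgroup of finite index. If $G$ is planar, then $\F$ is almost surely connected. If $G$ is not planar, then $\F$ almost surely has infinitely many components.
\end{theorem}

Only the second assertion is new. The standard generators of a surface group give a planar Cayley graph, and adding all words of length at most four creates a copy of $K_5$. Hence every surface group has Cayley graphs of both kinds. We do not address other treeable groups.

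\begin{theorem}\label{T:product}
Let $G_0$ be the graph of a regular tessellation of the hyperbolic plane by compact polygons, and let $H$ be a finite connected graph with at least two vertices. Then the free uniform spanning forest of the Cartesian product $G_0\times H$ almost surely has infinitely many components.
\end{theorem}

\subsection{Graphs with large complete minors}

Both theorems are consequences of the following one, which does not require transitivity.

\begin{theorem}\label{T:general}
Let $G=(V,E)$ be a $2$-connected graph on which a surface group $\Gamma$ acts freely with finitely many orbits. If every finite complete graph is a minor of $G$, then $\F$ almost surely has infinitely many components.
\end{theorem}

The link with planarity is a theorem of Thomassen \cite{Tho}: a one-ended vertex-transitive graph that is not planar has every finite complete graph as a minor.

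\subsection{About the proof and the layout of the paper}

Suppose that $\F$ is connected. Kirchhoff's formula then expresses the free current between the ends of an edge as a signed sum over finite cycles through that edge. This current has $\ell^1$ mass at least of order $K$ in the ball of radius $K$. In a nonplanar graph, two strands of a cycle can be made to cross, which reverses the sign of everything beyond the crossing. So cycles that offer many such opportunities nearly cancel. We prove that cycles offering few contribute only $O(\sqrt K)$, a contradiction.

That bound comes from gluing cycles together, and so we need to know how the probability of a cycle behaves under gluing. Here we use the approach of Angel, Barlow, Gurel-Gurevich and Nachmias \cite{ABGN}, which builds on \cite{BS96}. They place a planar graph in the unit disc and measure it in the \emph{Euclidean} metric. Squared edge lengths then behave like areas, and the graph, with reflection at the unit circle, obeys the energy estimates of a Euclidean domain. Reflection at infinity is the boundary condition of the free forest. Moreover, these estimates do not need the edges to be disjoint. In our setting the group action supplies the embedding in place of a circle packing, and we prove the estimates we need directly.

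Several other ideas are borrowed. Lemma~\ref{L:exposed} is a quantitative relative of the ``magic lemma'' of \cite{BS01}, in the hyperbolic form used by Hutchcroft \cite{Hut}. Concatenation of polygons and insertion of patterns go back to Hammersley \cite{Ham} and Kesten \cite{Kes}. Measures on cycles derived from spanning trees are studied in \cite{KK}.

Section~\ref{S:prelim} contains the geometry. Section~\ref{S:weights} proves the energy estimates and applies them to weights of cycles. Section~\ref{S:gates} contains the cancellation and the gluing argument, and Section~\ref{S:end} completes the proofs.

\section{Preliminaries}\label{S:prelim}

Let $G$ and $\Gamma$ be as in Theorem~\ref{T:general}, and let $\Delta$ be the maximal degree. Let $\Gamma$ act freely and cocompactly by isometries on the Poincar\'e disc $\D$, with origin $o$ and hyperbolic metric $d$. Choose an injective equivariant map $V\to\D$ and identify vertices with their images. This map is a quasi-isometry. Thus edges have bounded length, unit balls contain boundedly many vertices, and every curve can be followed within bounded distance by a walk in $G$. Also, $G$ is one-ended and nonamenable.

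The constants $c,C>0$ depend only on these data and on choices fixed once and for all. The word \emph{near} means within hyperbolic distance at most such a constant. We write $[p,q]$ for a geodesic segment and $d_G$ for the graph distance.

The \emph{picture centred at} $m\in\D$ is the image of $\D$ under a M\"obius automorphism taking $m$ to $0$. In this picture, $|p-q|_m$ is the Euclidean distance and $\delta_m(p)\asymp\ee^{-d(m,p)}$ is the distance from $p$ to the unit circle. We use the following elementary facts.
\begin{itemize}
\item[(P1)] $|p-q|_{m'}\le\ee^{d(m,m')}|p-q|_m$.
\item[(P2)] If $[p,q]$ passes within $\kappa$ of $m$, then $|q-m|_p\le C(\kappa)\ee^{-d(p,m)}$. Here $q$ may lie on the unit circle.
\item[(P3)] If $|p-q|_m\ge\eps$, then $[p,q]$ passes within $C(\eps)$ of $m$.
\item[(P4)] At most $C(\kappa)(L+1)$ points of a $\Gamma$-orbit lie within $\kappa$ of a segment of length $L$.
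\item[(P5)] Every edge $uv$ satisfies $|u-v|_m\le C\delta_m(v)$. For $\zeta\in\partial\D$ and $\rho>0$,
\[
\sum_{v\in V:\ |v-\zeta|_m\le\rho}\delta_m(v)^2\le C\rho^2 .
\]
\end{itemize}
The last bound is an area comparison: the Euclidean discs of radius $\delta_m(v)/2$ about the vertices have bounded overlap.

A vertex $y$ of a set $A\subset V$ is \emph{$r$-exposed} if some hyperbolic half-plane within distance $r$ of $y$ is disjoint from $A$.

\begin{lemma}[Transport to exposed vertices]\label{L:exposed}
There is $r_0\ge1$ with the following property. For every finite connected $A\subset V$ there is $\mu:A\times A\to[0,1]$ such that $\sum_{y'}\mu(y,y')=1$ for all $y$, $\mu(y,y')=0$ unless $y'$ is $r_0$-exposed, and
\[
\sum_{y:\ d(y,y')\ge j}\mu(y,y')\le C\ee^{-cj}\qquad\text{for all $y'\in A$ and $j\ge0$}.
\]
\end{lemma}

\begin{proof}
Use the upper half-plane model, with abscissa $u$ and height $h$. Choose $\eps<1/20$ so that any edge with an end of height at most $\eps h$ has Euclidean length at most $h/20$. Choose $\rho\ge1$ so that the rectangle $[u-h,u+h]\times[\eps h,h]$ lies within distance $\rho$ of $p=(u,h)$. Let $\rho'$ be the distance from $p$ to the two half-discs of radius $h/10$ centred at $(u\pm h/2,0)$, and put $r_0=\rho+\rho'$. By scaling, these constants do not depend on $p$.

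Call $p$ \emph{live} if $A$ has a vertex with abscissa $u$ and height at most $h$, and also a vertex of height at least $h$. Suppose that $p$ is live and that no $r_0$-exposed vertex lies within $\rho$ of $p$. We claim that $A$ has two vertices of height at most $h/10$ whose abscissae satisfy
\[
|u_1-u|\le h,\qquad |u_2-u|\le h,\qquad |u_1-u_2|\ge h/2 .
\]
If some vertex of $A$ lies within $\rho$ of $p$, it is not exposed, so both half-discs meet $A$ and the claim follows. Otherwise $A$ misses the rectangle. Follow a path in $A$ from the vertex below $p$ to a vertex of height at least $h$. By the choice of $\eps$, the path stays below height $\eps h$ up to and including its first vertex whose abscissa differs from $u$ by more than $h/2$. That vertex and the starting vertex prove the claim.

The points $(u_i,h/10)$ are live, and we call them the children of $p$. Starting from the live point $y\in A$, build a binary tree in this way, stopping at points that have an exposed vertex within distance $\rho$. The tree is finite because $A$ is. Each leaf of generation $j$ sends mass $2^{-j}$ to such an exposed vertex. This defines $\mu(y,\cdot)$.

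Descendants of $(u,h)$ have abscissa within $10h/9$ of $u$. It follows that the abscissae of two nodes of the same generation differ by more than their height. So boundedly many of them lie within $\rho$ of a given vertex $y'=(u',h')$. Further, if a node of generation $j$ does, then the root $y$ is near $(u',10^jh')$, and $d(y,y')\le C(j+1)$. Hence $y'$ receives total mass at most $C2^{-j}$ from generation $j$, summed over all roots, and the tail bound follows.
\end{proof}

Let $t:\D\to\R$ be the signed position of the orthogonal projection onto the real diameter, with $t(o)=0$. It is $1$-Lipschitz. Define the half-planes $H_r^-=\{t\le-r\}$ and $H_r^+=\{t\ge r\}$. By (P3), every geodesic from $H_1^-$ to $H_1^+$ passes near $o$.

We need a linkage theorem of Robertson and Seymour \cite[Section 5]{RS}. Let a finite graph contain $n\ge6$ disjoint, connected, pairwise adjacent \emph{branch sets}, and let $Z$ be a set of four vertices. Suppose that for every set $X$ of at most three vertices, every branch set disjoint from $X$ is joined to $Z$ by a path avoiding $X$. Then every partition of $Z$ into two pairs is realized by two disjoint paths.

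\begin{lemma}[A crossing]\label{L:cross}
There are a finite set $B\subset V$, four distinct vertices $a,b\in B\cap H_2^-$ and $a',b'\in B\cap H_2^+$, and $T_1\ge2$ such that the following hold.
\begin{enumerate}
\item Inside $B$ there is a pair $P_0$ of disjoint paths joining $a$ to $a'$ and $b$ to $b'$, and a pair $P_1$ of disjoint paths joining $a$ to $b'$ and $b$ to $a'$.
\item $B$ is disjoint from $H_{T_1}^\pm$. For every edge with both ends in $H_{T_1}^-$, there are two disjoint paths in $H_2^-$ from $\{a,b\}$ to these ends, meeting $B$ only in $a$ and $b$. The same holds with $a',b'$ and $H^+$ in place of $a,b$ and $H^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
By following curves at a large constant distance on either side of the real diameter, we find four disjoint rays, two with $t\to-\infty$ and two with $t\to+\infty$. If $|X|\le3$, then $G\setminus X$ has one infinite component, and by nonamenability its finite components have bounded size. Fix finite branch sets of a $K_n$ minor with $n$ large. The branch sets avoiding $X$ lie in a common component with at least $n-3$ vertices, which must be the infinite one. This component also contains one of the four rays.

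For any vertices $u,v$ there is a finite subgraph that connects them off $X$ whenever $|X|\le3$ and $G\setminus X$ connects them. Indeed, choose a path from $u$ to $v$. For each vertex $v_1$ on it choose, if possible, a path avoiding $v_1$. For each $v_2$ on that path choose one avoiding $v_1,v_2$, and repeat once more. Take the union of all these paths.

Let $B_0$ consist of the branch sets and of these finite subgraphs, for all $u$ in a branch set and all starting points $v$ of the rays. Choose points $a,b,a',b'$ on the rays, from which on the rays avoid $B_0$ and stay in $H_2^-$ or $H_2^+$. Let $B$ be the union of $B_0$ and the initial segments ending at these points. The linkage theorem applies to the graph induced on $B$ and gives (1).

Since $G$ is $2$-connected and has finitely many orbits, any two neighbours of a vertex $v$ are joined by a path of bounded length avoiding $v$. So there is $\rho$ such that any two vertices of a half-plane are joined within its $\rho$-neighbourhood, even after some other vertex is removed. Choose $T_1\ge\rho+2$ so that $H^\pm_{T_1-\rho}$ miss $B$. Consider the graph induced on $H^-_{T_1-\rho}$ and the two tails starting at $a$ and $b$. After the removal of any one vertex, one tail is intact and reaches $H^-_{T_1}$, and from there we can reach a surviving end of the given edge. Menger's theorem gives (2). The other side is the same.
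\end{proof}

Surface groups are residually finite. We therefore replace $\Gamma$ by a subgroup of finite index in which $d(o,go)$ is so large for $g\ne1$ that
\begin{equation}\label{e:sparse}
\text{for $g\ne1$, the set $gB$ misses $B$ and does not meet both $H_1^-$ and $H_1^+$.}
\end{equation}
The embedding of $G$ is unchanged. Let $V_0$ be a set of representatives of the orbits of $\Gamma$ on $V$.

\begin{lemma}\label{L:place}
Let $r,T>0$, and let $H$ be a half-plane within distance $r$ of a vertex $y$. For each sign there is $g\in\Gamma$ with $d(y,go)\le C(r,T)$ and $g(\D\setminus H_T^\pm)\subset H$.
\end{lemma}

\begin{proof}
We may assume $y\in V_0$. There is a finite family of open arcs of $\partial\D$ such that the ideal boundary of every such $H$ contains one of them. For an arc $J$ of the family, choose an element of $\Gamma$ whose attracting fixed point is in $J$ and whose repelling fixed point is interior to the ideal boundary of $H_T^\pm$. This is possible since pairs of fixed points are dense. A high power of this element serves for all $H$ whose ideal boundary contains $J$.
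\end{proof}

\section{Energy and the weight of a cycle}\label{S:weights}

Give each edge $e$ an orientation from $e^-$ to $e^+$, and write $d(e,e')$ for the distance between the tails. Put $\nabla f(e)=f(e^+)-f(e^-)$ and $\cE(f,f')=\sum_e\nabla f(e)\nabla f'(e)$, with $\cE(f)=\cE(f,f)$. Functions of finite energy, modulo constants, form a Hilbert space $\mathcal D$. Define $k_{u,v}\in\mathcal D$ by $\cE(k_{u,v},f)=f(u)-f(v)$ for all $f\in\mathcal D$, and set
\[
k_e=k_{e^+,e^-},\qquad Y(e,e')=\cE(k_e,k_{e'})=\nabla k_e(e').
\]
Then $Y(e,\cdot)$ is the free unit current, which is the limit of the unit currents in $G_n$. The transfer current theorem \cite{BP,BLPS} states that
\begin{equation}\label{e:tc}
\P(A\subset\F)=\det\bigl(Y(e,e')\bigr)_{e,e'\in A}\qquad\text{for every finite }A\subset E .
\end{equation}
Note that $k_e$ is the unique function of least energy with its own values at $e^-$ and $e^+$.

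\subsection{Euclidean test functions}

By (P5), a function that is $1$-Lipschitz in some picture has energy at most $C$. The next lemma is the counterpart of \cite[Corollary 5.2]{ABGN}.

\begin{lemma}[Logarithmic cutoff]\label{L:log}
For $m\in\D$, $\zeta\in\partial\D$ and $\ell\ge1$, the function
$\psi(v)=\min\{1,\ \ell^{-1}\log^+(1/|v-\zeta|_m)\}$
has $\cE(\psi)\le C/\ell$.
\end{lemma}

\begin{proof}
Consider an edge on which $\psi$ is not constant, and let $v$ be its end closer to $\zeta$. By (P5) and $\delta_m(v)\le|v-\zeta|_m$, we have $c\ee^{-\ell}\le|v-\zeta|_m\le1$, and the increment of $\psi$ is at most $C\delta_m(v)/(\ell|v-\zeta|_m)$. By (P5) again, each of the $O(\ell)$ relevant dyadic annuli about $\zeta$ contributes at most $C/\ell^2$.
\end{proof}

\begin{lemma}[Decay of the current]\label{L:decay}
For every edge $e$ and $r\ge0$,
\[
\sum_{e':\ d(e,e')\ge r}Y(e,e')^2\le C\ee^{-cr}.
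\]
\end{lemma}

\begin{proof}
We use Widman's hole-filling argument \cite{Wid}. Work in the picture centred at $e^-$ and write $k=k_e$. Let $J(r)\le Y(e,e)\le1$ be the energy of $k$ on the edges having an end at distance greater than $r$ from $e^-$. For large $r$ let $n=\lceil\ee^r\rceil$, and let $v_j$ be a vertex near the point at distance $r$ and angle $2\pi j/n$. Let $F$ be the piecewise linear function of the angle with $F(2\pi j/n)=k(v_j)$. Define $\tilde k=k$ in the ball of radius $r$ and $\tilde k(v)=F(\arg v)$ outside it. By minimality, $J(r)$ is at most the energy of $\tilde k$ on the same edges.

Along an edge $uv$ outside the ball, the angle changes by at most $C\delta(v)\le C/n$. So this edge contributes at most
\[
Cn^2\delta(v)^2\sum_j\bigl(k(v_{j+1})-k(v_j)\bigr)^2,
\]
the sum being over those $j$ with $2\pi j/n$ within $C/n$ of $\arg v$. By (P5), all such edges together contribute at most $C\sum_{j=1}^n(k(v_{j+1})-k(v_j))^2$. Each term here is at most $C$ times the energy of $k$ in a ball of bounded radius about $v_j$. The same bound holds for an edge that crosses the circle near $v_j$. These balls have bounded overlap, so for some constant $C_1$,
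\[
J(r+C_1)\le J(r)\le C\bigl(J(r-C_1)-J(r+C_1)\bigr).
\]
Thus $J(r+C_1)\le\frac{C}{C+1}J(r-C_1)$, and we iterate.
\end{proof}

\subsection{Weights}

For a finite set $U=\{u_0,\dots,u_n\}\subset V$, let $w(U)$ be the Gram determinant of $k_{u_1,u_0},\dots,k_{u_n,u_0}$, and let $\mathcal S(U)$ be their span. We obtain the same determinant from the elements $k_{u,v}$ indexed by the edges of any tree on $U$, since the change of basis has determinant $\pm1$. For a path or a cycle, $w$ denotes the weight of its vertex set. Cycles are finite and simple. By \eqref{e:tc},
\[
w(\alpha)=\P(\alpha\subset\F)\ \text{ for a path }\alpha,\qquad
w(\gamma)=\P(\gamma\setminus e\subset\F)\ \text{ for a cycle }\gamma\ni e .
\]
For fixed $e$ the latter events are disjoint. Hence
\begin{equation}\label{e:finite}
\sum_{\gamma\ni x}w(\gamma)\le\Delta\qquad\text{for every vertex }x .
\end{equation}

The orthogonal complement of $\mathcal S(U)$ consists of the functions constant on $U$. The projection of $k_{u,u_0}$ onto it, normalized to vanish on $U$, is the Green function $\gr_U(u,\cdot)$. It satisfies $\cE(\gr_U(u,\cdot),f)=f(u)$ for all $f$ of finite energy that vanish on $U$. Therefore, for finite $A$ disjoint from $U$,
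\begin{equation}\label{e:green}
w(U\cup A)=w(U)\det\bigl(\gr_U(u,v)\bigr)_{u,v\in A}.
\end{equation}
For $u\notin U$, the quantity $\gr_U(u,u)$ is the supremum of $f(u)^2/\cE(f)$ over such $f$. So
\begin{equation}\label{e:add}
\Delta^{-1}\le\frac{w(U\cup\{u\})}{w(U)}=\gr_U(u,u)\le d_G(u,U).
\end{equation}
Truncation shows that $0\le\gr_U(u,\cdot)\le\gr_U(u,u)$.

\begin{lemma}\label{L:green}
If $u,v\notin U$ are within graph distance $n$ of $U$ and $d(u,v)\ge2$, then $\gr_U(u,v)\le Cn^{3/2}d(u,v)^{-1/2}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:log} with $m=u$, with $\zeta$ the direction of $v$, and with $\ell=d(u,v)-1$. Then $\psi(u)=0$ and $\psi(v)=1$. Put $f=\gr_U(u,\cdot)$ and $f'=\gr_U(v,\cdot)$. Both have supremum and energy at most $n$, and
\[
\gr_U(u,v)=\cE(\psi f,f')-\cE(f,\psi f')
=\sum_e\nabla\psi(e)\bigl(f(e^-)\nabla f'(e)-f'(e^-)\nabla f(e)\bigr).
\]
Now use the Cauchy--Schwarz inequality.
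\end{proof}

\begin{lemma}[Joining]\label{L:join}
There is $T_0$ such that the following holds. If $U_1,U_2\subset V$ are finite nonempty sets contained in two half-planes at distance at least $T_0$, then $w(U_1\cup U_2)\ge c\,w(U_1)w(U_2)$.
\end{lemma}

\begin{proof}
Call the half-planes $H_1,H_2$, and let $m$ be the midpoint of their common perpendicular. Let $\Pi_i$ be the orthogonal projection onto $\mathcal S(U_i)$. Factoring the Gram determinant gives
\[
w(U_1\cup U_2)=w(U_1)\,w(U_2)\,\det(I-\Pi_1\Pi_2\Pi_1)\,\sup_f\frac{(f(U_1)-f(U_2))^2}{\cE(f)},
\]
where $f$ ranges over the nonzero elements of $\mathcal D$ constant on each $U_i$. For large $T_0$, the half-planes are at Euclidean distance at least $1$ in the picture centred at $m$. A Lipschitz test function shows that the supremum is at least $c$. The determinant is at least $1-\|\Pi_1\Pi_2\|_{\rm HS}^2$, so it suffices to make this Hilbert--Schmidt norm small.

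Given $f\in\mathcal D$, let $\tilde f=f$ on $H_i$. For $v\notin H_i$, let $\tilde f(v)$ be the value of $f$ at a vertex closest to the mirror image of $v$ in $\partial H_i$. This substitution is boundedly many to one and takes neighbours to vertices at bounded distance. Since $\Pi_if=\Pi_i\tilde f$, we get
\[
\cE(\Pi_if)\le\cE(\tilde f)\le C\sum_{e\in E_i}\nabla f(e)^2,
\]
where $E_i$ is the set of edges within a fixed distance of $H_i$. Apply this first with $i=1$ to an orthonormal basis of $\mathcal S(U_2)$, and then with $i=2$ to each $k_e$:
\[
\|\Pi_1\Pi_2\|_{\rm HS}^2\le C\sum_{e\in E_1}\cE(\Pi_2k_e)\le C\sum_{e\in E_1}\sum_{e'\in E_2}Y(e,e')^2 .
\]
By (P3), the geodesic between such edges $e,e'$ passes near $m$. By (P4), each $\Gamma$-orbit of pairs $(e,e')$ therefore occurs at most $C(d(e,e')+1)$ times. Hence the double sum is at most
\[
C\max_e\sum_{e':\ d(e,e')\ge T_0-C}\bigl(d(e,e')+1\bigr)Y(e,e')^2 ,
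\]
which tends to $0$ as $T_0\to\infty$ by Lemma~\ref{L:decay}.
\end{proof}

\begin{lemma}[Deleting an arc]\label{L:delete}
Let $\alpha$ be a path with distinct ends, and let $\beta$ range over the paths that complete it to a cycle. Then
\[
\sum_\beta w(\alpha\cup\beta)\le\Delta\,w(\alpha).
\]
If both ends of $\alpha$ are within distance $\kappa$ of $y$, and $Z=\{v:|v-\zeta|_y\le\ee^{-\ell}\}$ with $\zeta\in\partial\D$ and $\ell\ge1$, then
\[
\sum_{\beta:\ \beta\cap Z\ne\emptyset}w(\alpha\cup\beta)\le\frac{C(\kappa)}{\ell}\,w(\alpha).
\]
\end{lemma}

\begin{proof}
Fix the first edge $uu'$ of $\beta$, where $u$ is a chosen end of $\alpha$. Then $w(\alpha\cup\beta)$ is the probability that $\alpha\subset\F$ and that the rest of $\beta$ is the path in $\F$ from $u'$ to $\alpha$. These events are disjoint, which proves the first bound.

For the second we may assume that $\ell$ is large. Then the ends of $\alpha$ are not in $Z$, and we may assume $u'\notin\alpha$. The function $\psi$ of Lemma~\ref{L:log}, with $m=y$, equals $1$ on $Z$ and is at most $1/2$ at $u'$. So the effective conductance between $u'$ and $Z$ in $G_n$ is at most $C/\ell$.

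Given that the uniform spanning tree of $G_n$ contains $\alpha$, its path from $u'$ to $\alpha$ is the loop erasure of a random walk stopped on $\alpha$ \cite{Pem}. An excursion of this walk from $u'$ visits $Z$ with probability at most $C/(\ell\deg u')$, and starts with a step to $u$ with probability $1/\deg u'$. Hence the walk visits $Z$ before $\alpha$ with probability at most $C/\ell$. Let $n\to\infty$ in any finite partial sum over $\beta$, and sum over $u'$.
\end{proof}

From now on we fix $T=\max\{T_0,T_1\}$.

\section{Gates}\label{S:gates}

Let $g\in\Gamma$. Suppose that a cycle $\gamma$ is the union of $gP_0$ or $gP_1$, a path from $ga$ to $gb$, and a path from $ga'$ to $gb'$, and that the last two paths have no interior vertex in $gB$. We call these two paths the \emph{sides} of $g$, and we say that $g$ is
\begin{itemize}
\item a \emph{switch} of $\gamma$ if no set $hB$ with $h\ne g$ meets both sides;
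\item a \emph{gate} if the sides lie in $gH_1^-$ and $gH_1^+$ respectively;
\item a \emph{strong gate} if they lie in $gH_2^-$ and $gH_2^+$ respectively.
\end{itemize}
By \eqref{e:sparse}, every gate is a switch. We say that $g$ \emph{separates} two vertices, or two edges, if they lie on different sides. Let $S(\gamma;x,y)$ be the number of gates of $\gamma$ separating the vertices $x,y\in\gamma$.

If a gate $g$ separates $x$ from $y$, then $[x,y]$ passes near $go$. If it does not also separate $x'\in\gamma$ from $y'\in\gamma$, then $[x,x']$ or $[y,y']$ passes near $go$. So (P4) gives
\begin{equation}\label{e:lip}
\begin{gathered}
S(\gamma;x,y)\le C\bigl(d(x,y)+1\bigr),\\
|S(\gamma;x,y)-S(\gamma;x',y')|\le C\bigl(d(x,x')+d(y,y')+1\bigr).
\end{gathered}
\end{equation}

\subsection{Cancellation}

For distinct edges $e,e'$ of $\gamma$, let $\sigma_\gamma(e,e')=1$ if some orientation of $\gamma$ agrees with both of them, and $-1$ otherwise.

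\begin{proposition}\label{P:cancel}
For every $\eta>0$ there is $s$ such that for all distinct edges $e,e'$, with tails $x,y$,
\[
\Bigl|\sum_{\gamma\ni e,e'}\sigma_\gamma(e,e')\,w(\gamma)\Bigr|
\le\sum_{\substack{\gamma\ni e,e'\\ S(\gamma;x,y)\le s}}w(\gamma)+\eta\sum_{\gamma\ni e,e'}w(\gamma).
\]
\end{proposition}

\begin{proof}
Let $\mathcal G(\gamma)$ be the set of switches separating $e$ from $e'$. Since the translates of $B$ are disjoint, $|\mathcal G(\gamma)|\ge S(\gamma;x,y)-2$. To \emph{flip} $h\in\mathcal G(\gamma)$ is to exchange $hP_0$ and $hP_1$. The result is a cycle through $e$ and $e'$ in which one side of $h$ has been reversed relative to the other, so $\sigma$ changes sign.

Flipping $h$ does not change $\mathcal G(\gamma)$. Clearly $h$ remains in this set. If $g\in\mathcal G(\gamma)$ and $g\ne h$, then $hB$ meets only one side of $g$. The flip replaces that side by a path with the same ends, which meets the same translates of $B$ and leaves $e,e'$ on their respective sides. So $g$ remains in the set. The reverse inclusion holds because flipping is an involution.

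Fix $n$ and $D$, and take $s$ so large that any $s-1$ elements of $\Gamma$ include $g_1,\dots,g_n$ with the points $g_jo$ at mutual distance at least $D$. When $|\mathcal G(\gamma)|\ge s-1$, choose such elements by a rule depending only on $\mathcal G(\gamma)$. All other cycles have $S(\gamma;x,y)\le s$. The flips at the chosen elements partition the cycles with $|\mathcal G(\gamma)|\ge s-1$ into classes $\{\gamma_\omega:\omega\in\{0,1\}^n\}$, where $\gamma_\omega$ contains $g_jP_{\omega_j}$.

Consider one class. Let $A_j^i$ be the set of interior vertices of the two paths $g_jP_i$. The vertex set of $\gamma_\omega$ is the disjoint union of the sets $A_j^{\omega_j}$ and of a set $U$ that does not depend on $\omega$. By \eqref{e:green},
\[
w(\gamma_\omega)=w(U)\det\bigl(\gr_U(u,v)\bigr)_{u,v\in\bigcup_jA_j^{\omega_j}} .
\]
All entries are at most $|B|$. By \eqref{e:add}, the diagonal blocks have determinants $\lambda_j^i=w(U\cup A_j^i)/w(U)$ in an interval $[c,C]$ independent of $n$ and $D$. By Lemma~\ref{L:green}, the other entries are $O(D^{-1/2})$. Thus, for fixed $n$ and $D\to\infty$, uniformly over all classes,
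\[
w(\gamma_\omega)=(1+o(1))\,w(U)\prod_j\lambda_j^{\omega_j}.
\]
It follows that
\[
\frac{\bigl|\sum_\omega(-1)^{\omega_1+\dots+\omega_n}w(\gamma_\omega)\bigr|}{\sum_\omega w(\gamma_\omega)}
\le\prod_{j=1}^n\frac{|\lambda_j^0-\lambda_j^1|}{\lambda_j^0+\lambda_j^1}+o(1)\le(1-c)^n+o(1).
\]
Choose $n$ and then $D$ so that this is at most $\eta$, and sum over the classes. The sums converge absolutely by \eqref{e:finite}.
\end{proof}

\subsection{Cycles with few gates}

For $K\ge1$ and $s\in[0,\infty]$ define
\[
M(K,s)=\sum_{[\gamma]}w(\gamma)\,\#\bigl\{(x,y)\in\gamma\times\gamma:\ d(x,y)\le K,\ S(\gamma;x,y)\le s\bigr\},
\]
where the sum is over $\Gamma$-orbits of cycles. Since $\Gamma$ is torsion-free and acts freely, this is also the sum of $w(\gamma)$ over all such triples $(\gamma,x,y)$ with $x\in V_0$. Define $M^*(K,s)$ in the same way, counting only pairs in which both $x$ and $y$ are $r_0$-exposed in $\gamma$.

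\begin{proposition}\label{P:count}
$M^*(K,s)\le C(s+\sqrt K)$.
\end{proposition}

The idea is to attach a very large cycle at $y$, through a new gate. The result is again a very large cycle, and the new gate is one of its first few. So if $M^*$ were large, the total weight of very large cycles would exceed itself.

\begin{proof}
Let $K_0$ be a large constant, and put $\ell=\sqrt K$. By \eqref{e:finite}, triples with $d(x,y)\le K_0$ contribute at most $C$. Let $\mathcal A$ be any finite set of the remaining triples $(\gamma_1,x,y)$, with $x\in V_0$. It suffices to bound $\sum_{\mathcal A}w(\gamma_1)$.

\smallskip
\emph{Step 1: stems.} Let $(\gamma_1,x,y)\in\mathcal A$. In the picture centred at $x$, a half-plane witnessing that $x$ is exposed contains a half-plane $H_x$ whose Euclidean diameter, and Euclidean distance from $y$, are both at least $c$. Thus $d(x,H_x)\le r_1$ for a constant $r_1\ge r_0$. Define $H_y$ in the same way, exchanging $x$ and $y$. By (P3) and (P2), all points of $H_y$, and all points near $y$, are within $C\ee^{-d(x,y)}$ of $y$ in the picture centred at $x$. As $K_0$ is large, $H_x$ contains none of these points.

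By Lemma~\ref{L:place} there is $g$, with $go$ near $y$, such that $g(\D\setminus H_T^-)\subset H_y$. In particular $\gamma_1\subset gH_T^-$. Apply Lemma~\ref{L:cross}(2), translated by $g$, to an edge of $\gamma_1$ at $y$. The two paths can be taken of bounded length, since the edge has finitely many possible positions relative to $g$. Run them from $ga$ and $gb$ until they first meet $\gamma_1$, and call the resulting paths \emph{connectors}. Their ends cut $\gamma_1$ into an arc $\alpha_1$ containing $x$ and another arc $\beta_1$.

The \emph{stem} of the triple consists of $x,y,g$, the connectors and $\alpha_1$. Its weight is $w(\alpha_1)$. Let $\zeta\in\partial\D$ be the end of the ray from $y$ through $x$, and let $Z=\{v:|v-\zeta|_y\le\ee^{-\ell}\}$. Call the triple \emph{short} if $\beta_1$ avoids $Z$. Let $W$ be the total weight of all stems, and $W_0$ the total weight of the stems that come from at least one short triple. Triples with the same stem differ only in $\beta_1$, so Lemma~\ref{L:delete} gives
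\begin{equation}\label{e:stems}
\sum_{\mathcal A}w(\gamma_1)\le\Delta W_0+\frac C\ell\,W .
\end{equation}

\emph{Step 2: heads.} Take $N$ much larger than the diameters of all cycles in $\mathcal A$. Let $\mathcal Q$ be the set of pairs $(\gamma_2,x_2)$ such that $x_2\in V_0$ is $r_1$-exposed in $\gamma_2$ and $\gamma_2$ has a vertex at distance at least $N$ from $x_2$. Put $q=\sum_{\mathcal Q}w(\gamma_2)$. By \eqref{e:finite}, $q<\infty$. Also $q>0$: by $2$-connectivity there are cycles of arbitrarily large diameter, and a vertex of a cycle farthest from $o$ is $1$-exposed.

By Lemma~\ref{L:place}, each pair in $\mathcal Q$ has a translate with $\gamma_2\subset H_T^+$ and $x_2$ near $o$. Distinct pairs have distinct translates. As in Step 1, join $a'$ and $b'$ to the translated cycle by two connectors of bounded length. Keep an arc $\alpha_2$ between their ends that contains a vertex at distance at least $N$ from $x_2$. The translated vertex $x_2$, the connectors and $\alpha_2$ form a \emph{head}, of weight $w(\alpha_2)$. By Lemma~\ref{L:delete}, the total weight of all heads is at least $q/\Delta$.

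\smallskip
\emph{Step 3: gluing.} Given a stem and a head, let $\gamma$ be the union of $\alpha_1$, its connectors, $gP_0$, and the images under $g$ of $\alpha_2$ and its connectors. This is a cycle, and $g$ is a strong gate of it. By Lemma~\ref{L:join} and \eqref{e:add},
\begin{equation}\label{e:glue}
w(\gamma)\ge c\,w(\alpha_1)\,w(\alpha_2).
\end{equation}
Every vertex of $\gamma$ is in $\alpha_1$, in $H_y$, or near $y$. So $\gamma$ avoids $H_x$. Geodesics from $x$ to $g\alpha_2$ pass near $go$, so $\gamma$ has a vertex at distance at least $d(x,y)+N-C\ge N$ from $x$. Therefore $(\gamma,x)\in\mathcal Q$.

\smallskip
\emph{Step 4: multiplicity.} Fix $(\gamma,x)\in\mathcal Q$ and a vertex $z\in\gamma$ farthest from $x$. Suppose a stem and a head produce $(\gamma,x)$. By the choice of $N$ we have $z\in g\alpha_2$. So $g$ is a strong gate separating $x$ from $z$, the point $go$ is near $[x,z]$, and $d(x,go)\le K+C$. This leaves at most $CK$ possibilities for $g$. Given $g$, there are boundedly many possibilities for $y$, $x_2$ and the connectors, and these determine the stem and the head.

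Now suppose that the stem comes from a short triple $(\gamma_1,x,y)$. We claim that $\gamma$ has at most $C(s+\ell)$ strong gates $h$ that separate $x$ from $z$ and satisfy $d(x,ho)\le d(x,go)$. Applied to the admissible $g$ farthest from $x$, the claim shows that such stems give at most $C(s+\ell)$ possibilities for $g$.

For each such $h$, both $ho$ and $y$ are near $[x,z]$, and hence
\begin{equation}\label{e:order}
d(x,y)\ge d(x,ho)+d(ho,y)-C .
\end{equation}
Let $C_2$ be a large constant. By (P4), at most $C\ell$ of these $h$ have $d(ho,y)\le\ell+C_2$. We show that each of the others is a gate of $\gamma_1$ separating $x$ from $y$. Since $S(\gamma_1;x,y)\le s$, this will prove the claim.

Assume $x\in hH_2^-$ and $z\in hH_2^+$; the other case is symmetric. Let $O=\{p\in\D:|p-y|_{ho}<\eps\}$. We choose the constant $\eps$, depending only on $B$, so that
\[
\text{if $\delta_{ho}(y)<\eps$ and $O$ meets $hH_2^+$, then $O\subset hH_1^+\setminus hB$.}
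\]
Write $\gamma=\alpha_1\cup\pi$, where $\pi$ is the complementary arc. For every vertex $p$ of $\pi$, the geodesic $[x,p]$ passes near $y$. By (P2), (P1) and \eqref{e:order},
\[
|p-y|_{ho}\le\ee^{d(x,ho)}\cdot C\ee^{-d(x,y)}\le C\ee^{-d(ho,y)} .
\]
For large $C_2$ we conclude that $\pi\subset O$ and $\delta_{ho}(y)<\eps$. Since $z\in\pi$, we get $O\subset hH_1^+\setminus hB$. So $x\notin O$, and $\pi$ is a subpath of the side of $h$ containing $z$.

Next suppose that some vertex $p\in\beta_1$ is not in $O$. By (P3), both $[y,p]$ and $[y,x]$ pass near $ho$. By (P2), $|p-\zeta|_y\le C\ee^{-d(y,ho)}\le\ee^{-\ell}$, which is impossible for a short triple. Hence $\beta_1\subset O$.

The cycle $\gamma_1$ is obtained from $\gamma$ by replacing $\pi$ with $\beta_1$. This changes only the side of $h$ containing $z$, and the new side lies in $hH_1^+$ and has no interior vertex in $hB$. Since $y\in\gamma_1\cap O$, the new side contains $y$. This proves the claim.

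\smallskip
\emph{Step 5: conclusion.} Sum \eqref{e:glue} over stems and heads. Steps 2--4 give
\[
c\,W\frac q\Delta\le CKq,\qquad c\,W_0\frac q\Delta\le C(s+\ell)q .
\]
Since $0<q<\infty$, we have $W\le CK$ and $W_0\le C(s+\ell)$. Substituting in \eqref{e:stems}, and recalling that $\ell=\sqrt K$, finishes the proof.
\end{proof}

\begin{corollary}\label{C:count}
$M(K,s)\le C(s+\sqrt K)$ and $M(K,\infty)\le CK$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{L:exposed} to one cycle in each orbit. Spread each pair $(x,y)$ over the exposed pairs $(x',y')$ with weights $\mu(x,x')\mu(y,y')$. Group the terms by the integer parts $i$ and $j$ of $d(x,x')$ and $d(y,y')$. By \eqref{e:lip} and Proposition~\ref{P:count},
\[
M(K,s)\le C\sum_{i,j\ge0}\ee^{-c(i+j)}M^*\bigl(K+i+j+2,\ s+C(i+j+1)\bigr)\le C(s+\sqrt K).
\]
By \eqref{e:lip} again, $M(K,\infty)=M(K,CK)$.
\end{proof}

\section{The number of trees}\label{S:end}

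\begin{proof}[Proof of Theorem~\ref{T:general}]
The graph $G$, rooted at a uniform vertex of $V_0$, is unimodular. On a unimodular random graph of bounded degree, the free forest almost surely has one or infinitely many components \cite{HN17,Tim}. The forest is also $\Gamma$-ergodic, since it is tail trivial \cite{BLPS}. So it suffices to reach a contradiction from the assumption that $\F$ is almost surely connected.

Fix an edge $e$. By Kirchhoff's formula \cite[Chapter 4]{LP}, the unit current between the ends of $e$ in $G_n$ is the expectation of the unit flow along the path joining them in the uniform spanning tree. The probability that this path is a given finite path $\alpha$ converges to $w(\alpha)$. By our assumption these limits sum to $1$, so the law of the path converges in total variation. Therefore
\[
|Y(e,e')|=\Bigl|\sum_{\gamma\ni e,e'}\sigma_\gamma(e,e')\,w(\gamma)\Bigr|\qquad\text{for }e'\ne e .
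\]
Given $\eta>0$, take $s$ from Proposition~\ref{P:cancel}. By Corollary~\ref{C:count},
\[
\sum_{e'\ne e:\ d(e,e')\le K}|Y(e,e')|\le\Delta M(K,s)+\eta\Delta M(K,\infty)\le C(s+\sqrt K)+C\eta K .
\]
Since $\eta$ is arbitrary, the left side is $o(K)$.

Let $\rho$ be the maximal length of an edge, and let $A_r=\{v:r<d(e^-,v)\le r+\rho\}$. Any two vertices of $A_r$ are joined by a path that stays near the circle of radius $r$ about $e^-$. So the oscillation of $k_e$ on $A_r$ is at most
\[
\sum_{e':\ |d(e,e')-r|\le C}|Y(e,e')| ,
\]
and this tends to $0$ along a sequence $r\to\infty$. Outside the ball of radius $r$, truncate $k_e$ at its minimum and maximum on $A_r$. This does not increase the energy, so by uniqueness of the minimizer it changes nothing. It follows that $k_e$ has a limit at infinity, which we normalize to be $0$.

The functions $k_e-\max\{-\eps,\min\{k_e,\eps\}\}$ are finitely supported, and they converge to $k_e$ in energy as $\eps\to0$. The functions $k_e$, $e\in E$, span a dense subspace of $\mathcal D$. So finitely supported functions are dense in $\mathcal D$, which means that the free and wired forests of $G$ coincide \cite{BLPS}. But the wired forest is disconnected whenever two independent random walks have a positive chance of never intersecting \cite{BLPS}. This is the case on a nonamenable graph of bounded degree, and we have a contradiction.
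\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The graph $G$ is quasi-isometric to the hyperbolic plane, so it is one-ended. If it is planar, then it is the graph of a locally finite tessellation of the plane \cite{Bab}, and $\F$ is connected by \cite{HN19}.

Suppose that $G$ is not planar. By Thomassen's theorem it has all finite complete graphs as minors. It is also $2$-connected. Indeed, removing a cut vertex would leave a finite component, and such a component contains a vertex that is not a cut vertex, contrary to transitivity. Theorem~\ref{T:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:product}]
The symmetry group of the tessellation has a surface subgroup of finite index, which acts freely on $G_0\times H$ with finitely many orbits. A Cartesian product of two connected graphs, each with at least two vertices, is $2$-connected.

The product contains $G_0\times K_2$, which is vertex-transitive and one-ended. It is not planar: $G_0$ has a $K_4$ minor, and contracting a large connected part of the other layer extends this to a $K_5$ minor. By Thomassen's theorem, $G_0\times K_2$, and hence $G_0\times H$, has all finite complete graphs as minors. Theorem~\ref{T:general} applies again.
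\end{proof}

\end{document}
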